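\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\re}{Re}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem*{nb}{Remark}

\title[Volume of balls in Funk and Hilbert geometry]
{Ellipsoids maximise the volume of balls in Funk and Hilbert geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Faifman's conjecture that ellipsoids uniquely maximise the
Holmes--Thompson volume of optimally centred Funk balls, for every radius and in
every dimension. For the same measure, a ball of any Hilbert geometry, with any
centre, is at most as large as the hyperbolic ball of the same radius.
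\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the Funk and Hilbert geometries whose balls have the
largest volume. They are those of the ellipsoids, as D.~Faifman \cite{Fai}
conjectured for the Funk metric.

For Riemannian manifolds the model result is Bishop's theorem: under
completeness and the bound $\mathrm{Ric}\ge-(n-1)$, no ball is larger than the
hyperbolic ball of the same radius. A Hilbert metric is in general only a
continuous Finsler metric, and that argument does not apply. B.~Colbois and
C.~Vernicos \cite{CV} showed nevertheless that the volume of a Hilbert ball of
radius $R$ is bounded in terms of $R$ and $n$ alone, and used this to pass from
Gromov hyperbolicity to a spectral gap. Their bound grows like $e^{4nR}$, and
they do not consider the extremal problem.

We first fix the definitions. Let $K\subset\R^n$, $n\ge2$, be a convex body,
that is, a compact convex set with non-empty interior. No regularity is assumed.
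We write $|A|$ for Lebesgue measure, $\mathbb B$ for the Euclidean unit ball, and
$\omega_n=|\mathbb B|$. When $0\in\inte K$, we put
\[
\|x\|_K=\inf\{t>0: x\in tK\},\qquad
K^\circ=\{y:\ip xy\le1\text{ for all }x\in K\}.
\]
Thus $\ip xy\le\|x\|_K\|y\|_{K^\circ}$ for all $x,y\in\R^n$.

Given distinct $q,x\in\inte K$, let $b$ be the point where the ray from $q$
through $x$ leaves $K$. The Funk and Hilbert distances are
\[
d^F_K(q,x)=\ln\frac{|q-b|}{|x-b|},\qquad
d_K(q,x)=\frac{d_K^F(q,x)+d_K^F(x,q)}2 .
\]
The open Hilbert ball is denoted $B_K(q,R)$. The forward Funk ball is
\[
B^F_K(q,R)=\{x:d_K^F(q,x)<R\}=q+(1-e^{-R})(\inte K-q).
\]
The Funk metric is Finslerian, with unit ball $K-x$ at the point $x$. Its
Holmes--Thompson measure is therefore
\[
\mu_K(A)=\frac1{\omega_n}\int_A|(K-x)^\circ|\,dx .
\]
Although $d_K^F$ is only affinely invariant, $\mu_K$ is projectively invariant
\cite{Fai}, so it is also a natural measure for the Hilbert geometry.

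\begin{nb}
All our sharp statements concern $\mu_K$. The Busemann and Holmes--Thompson
measures of the Hilbert metric itself agree with $\mu_K$ up to factors depending
on $n$. For those two measures we obtain the optimal order of growth
(Corollary~\ref{growth}), but not the optimal constant.
\end{nb}

For $K=\mathbb B$ the distance $d_K$ is that of the Klein model, and
$d\mu_K=(1-|x|^2)^{-(n+1)/2}dx$ is the hyperbolic volume. Hence
\begin{equation}\label{hyp}
\mu_{\mathbb B}(r\mathbb B)=V_n(\artanh r),\qquad\text{where }
V_n(R)=n\omega_n\int_0^R\sinh^{n-1}t\,dt .
\end{equation}
Faifman's conjecture says that, for each $R>0$, the affine invariant
$\inf_q\mu_K(B_K^F(q,R))$ is maximal exactly when $K$ is an ellipsoid. As
$R\to0$ it reduces to the Blaschke--Santal\'o inequality: the normalised volume
product
\[
P(K,q)=\omega_n^{-2}\,|K|\,|(K-q)^\circ|
\]
is at most $1$ when $q$ is the centroid of $K$, with equality only for
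ellipsoids (see \cite{MP}). As $R\to\infty$ it reduces to the centro-affine
isoperimetric inequality. Faifman proved the conjecture for unconditional
bodies. To our knowledge it has remained open otherwise, even for centrally
symmetric bodies.

For Hilbert balls, the sharp results we know of concern $R\to\infty$.
N.~Tholozan \cite{Tho} proved that the volume entropy is at most $n-1$, and
another proof is in \cite{VW}. For sufficiently regular bodies the leading
coefficient of the volume is the centro-projective area of \cite{BBV}, which
ellipsoids maximise by a theorem of C.~Vernicos and D.~Yang \cite{VY}. The
problem of \emph{minimising} the volume of Funk balls is studied in \cite{FVW}.
Its limit as $R\to0$ is Mahler's conjecture, a proof of which is announced in
\cite{OAI}. We do not address that problem.

Our main result settles Faifman's conjecture in a quantitative form.

\begin{theo}\label{funk}
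Let $K\subset\R^n$ be a convex body, $R>0$ and $r=1-e^{-R}$. If $q\in\inte K$
satisfies $P(K,q)\le1$, in particular if $q$ is the centroid of $K$, then
\[
\mu_K\bigl(B_K^F(q,R)\bigr)\le P(K,q)^{\frac1{1+r}}\;V_n(\artanh r).
\]
Consequently $\inf_q\mu_K(B_K^F(q,R))\le V_n(\artanh r)$, and equality holds if
and only if $K$ is an ellipsoid.
\end{theo}

In Hilbert geometry the centre need not be chosen, and the result takes the form
of Bishop's theorem.

\begin{theo}\label{hilbert}
For every convex body $K\subset\R^n$, every $q\in\inte K$ and every $R>0$,
\[
\mu_K\bigl(B_K(q,R)\bigr)\le V_n(R).
\]
Equality for a single pair $(q,R)$ holds if and only if $K$ is an ellipsoid.
\end{theo}

For symmetric bodies the Funk volume is a series with positive coefficients in
the even moments of $\ip xy$ on $K\times K^\circ$. We can then compare these
moments one at a time.

\begin{theo}\label{moments}
Let $K=-K$ be a convex body in $\R^n$ and let $s>-1$. Then
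\[
\int_K\int_{K^\circ}|\ip xy|^s\,dy\,dx\le
P(K,0)^{1/2}\int_{\mathbb B}\int_{\mathbb B}|\ip xy|^s\,dy\,dx .
\]
In particular the left side is maximal exactly for ellipsoids.
\end{theo}

The maximality for $s=2$ was conjectured by K.~Ball, who proved it for
unconditional bodies \cite{Bal}; a proof for all symmetric bodies has been
announced in \cite{BPS}. Faifman \cite{Fai} treated even integers $s$ for
unconditional bodies, extending \cite{Bal} and \cite{HL}.

Here is how the proofs go. Like \cite{CV}, we link the volume
of balls with an operator estimate, using only bounds that are uniform over all
convex bodies. We use the link in the opposite direction, and with a different
operator. In Section~\ref{secfunk} the volume of a Funk ball is written as an
average of Gaussian-type integrals. Each of these is bounded by the norm of an
integral operator, and that norm is largest in the Euclidean case.

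In Section~\ref{sechilb} we compute a Hilbert ball along each chord through its
centre, as in \cite{CV}, and compare it with the Funk ball in a well-chosen
projective chart. We then apply their argument with closed, projectively
invariant families of domains. It shows that almost maximal volume forces
Gromov hyperbolicity and a spectral gap on plane sections.

The two analytic tools are proved afterwards: the averaging formula in
Section~\ref{secformula}, and the operator inequality in
Section~\ref{seckernel}. The second is the main new ingredient. Neither proof
depends on the earlier sections. Section~\ref{secmom} proves
Theorem~\ref{moments} by a variant of the same method.

\section{The volume product controls the volume of Funk balls}\label{secfunk}

In this section $0\in\inte K$ and $P=P(K,0)$. By a \emph{gauge} we mean a
continuous function $N\colon\R^n\to[0,\infty)$ which is positively homogeneous
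of degree one and vanishes only at $0$. It need not be convex or even.
Theorem~\ref{funk} will follow from the next statement, whose extra generality
is needed for Hilbert balls.

\begin{prop}\label{compare}
Assume $P\le1$. Let $0<r<1$, and let $N$ be a gauge with $r\|x\|_K<N(x)$ for all
$x\ne0$. Suppose that for each $\sigma\in(0,r)$ there is a gauge $Q$ such that
\begin{equation}\label{hypQ}
N^2\ge\sigma\|\cdot\|_K^2+(1-\sigma)Q^2
\qquad\text{and}\qquad |\{Q\le1\}|\le|K| .
\end{equation}
Then $\mu_K(\{N<r\})\le P^{\frac1{1+r}}\,V_n(\artanh r)$.
\end{prop}

The idea is to replace the sets $\{N<r\}$ and $K^\circ$ by Gaussian profiles.
Put
\[
E_N(\sigma)=\iint_{\R^n\times\R^n}
\exp\Bigl(-\tfrac12N(x)^2-\tfrac12\|y\|_{K^\circ}^2+\sigma\ip xy\Bigr)\,dx\,dy .
\]
Integrals of this type already appear in \cite{Fai}. We use the following two
results, proved in Sections~\ref{secformula} and~\ref{seckernel}.

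\begin{prop}\label{formula}
Let $r>0$ and let $N$ be a gauge with $r\|x\|_K<N(x)$ for all $x\neq0$. Then
\[
\mu_K(\{N<r\})=\frac{2}{\pi\,n!\,\omega_n}
\int_0^r\frac{\sigma^n\,E_N(\sigma)}{\sqrt{r^2-\sigma^2}}\,d\sigma .
\]
\end{prop}

\begin{theo}\label{kernel}
Let $\varphi,\psi\colon\R^n\to\R\cup\{+\infty\}$ be Borel functions such that
\[
\Delta(x,y):=\varphi(x)+\psi(y)-\ip xy\ge0\qquad\text{for all }x,y .
\]
Let $0<\sigma<1$, $p=1+\sigma$ and $\kappa=2\pi/(1-\sigma^2)$. Then, for all
non-negative $f,g\in L^p(\R^n)$,
\[
\iint f(x)g(y)\,e^{-\sigma\Delta(x,y)}\,dx\,dy\le
\kappa^{n\sigma/p}(1-\sigma^2)^{n/2}\,\|f\|_p\|g\|_p .
\]
\end{theo}

\begin{proof}[Proof of Proposition \ref{compare}]
Fix $\sigma\in(0,r)$ and a gauge $Q$ satisfying \eqref{hypQ}. The functions
$\varphi=\frac12\|\cdot\|_K^2$ and $\psi=\frac12\|\cdot\|_{K^\circ}^2$ satisfy
$\Delta\ge0$. Set
\[
f=\exp\bigl(-\tfrac{1-\sigma}2Q^2\bigr),\qquad
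g=\exp\bigl(-\tfrac{1-\sigma}2\|\cdot\|_{K^\circ}^2\bigr).
\]
By the first condition in \eqref{hypQ}, the integrand of $E_N(\sigma)$ is at
most $f(x)g(y)e^{-\sigma\Delta(x,y)}$.

For any gauge $Q$ and any $c>0$, polar coordinates give
\[
\int_{\R^n}e^{-cQ^2/2}=\Bigl(\frac{2\pi}c\Bigr)^{n/2}\frac{|\{Q\le1\}|}{\omega_n}.
\]
With $c=p(1-\sigma)=1-\sigma^2$, the second condition in \eqref{hypQ} yields
$\|f\|_p\|g\|_p\le(\kappa^nP)^{1/p}$. Theorem~\ref{kernel} now gives
\begin{equation}\label{Ebound}
E_N(\sigma)\le\kappa^n(1-\sigma^2)^{n/2}P^{\frac1{1+\sigma}}
\le\frac{(2\pi)^n}{(1-\sigma^2)^{n/2}}\,P^{\frac1{1+r}},
\end{equation}
where the last step uses $P\le1$ and $\sigma<r$.

When $K=\mathbb B$ and $N$ is the Euclidean norm, $E_N(\sigma)$ is a Gaussian
integral, equal to $(2\pi)^n(1-\sigma^2)^{-n/2}$. Apply
Proposition~\ref{formula} both to $(K,N)$ and to this Euclidean pair. Since the
weight in that formula is positive, \eqref{Ebound} gives
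$\mu_K(\{N<r\})\le P^{1/(1+r)}\mu_{\mathbb B}(r\mathbb B)$. We conclude by
\eqref{hyp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{funk}]
Translate $q$ to the origin. Then $B_K^F(0,R)=\{\|\cdot\|_K<r\}$, and the first
assertion is Proposition~\ref{compare} with $N=Q=\|\cdot\|_K$.

If $K$ is not an ellipsoid, its centroid $q$ satisfies $P(K,q)<1$, so the
infimum is strictly less than $V_n(\artanh r)$.

If $K$ is an ellipsoid, we may assume $K=\mathbb B$. The density of
$\mu_{\mathbb B}$ is even and convex, and
$B^F_{\mathbb B}(q,R)=(1-r)q+r\inte\mathbb B$. The volume of this ball is thus
an even convex function of $q$. Its minimum is attained at $q=0$, where it
equals $V_n(\artanh r)$.
\end{proof}

\begin{nb}
The ratio of the two sides of the first inequality in Theorem~\ref{funk} tends
to $1$ as $R\to0$, for every $K$. The Blaschke--Santal\'o inequality is an
ingredient of the proof: it provides a centre with $P\le1$ and the equality
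case.
\end{nb}

\section{From Funk balls to Hilbert balls}\label{sechilb}

We prove the following refinement of Theorem~\ref{hilbert}.

\begin{theo}\label{refined}
If $0\in\inte K$ and $P(K,0)\le1$, then for every $R>0$
\[
\mu_K\bigl(B_K(0,R)\bigr)\le P(K,0)^{\frac1{1+\tanh R}}\;V_n(R).
\]
\end{theo}

The first point is that the hypothesis can always be arranged.

\subsection{Choice of a projective chart}

The next lemma is well known. We include the computation, which also checks the
invariance of $\mu_K$ that we need.

\begin{lemma}\label{chart}
Let $q\in\inte K$. There is a projective transformation $T$ mapping $K$ onto a
convex body $K'$ whose centroid is $T(q)=0$. It carries $d_K$ to $d_{K'}$ and
$\mu_K$ to $\mu_{K'}$.
\end{lemma}

\begin{proof}
Assume $q=0$. Let $z\in\inte K^\circ$ be the Santal\'o point of $K^\circ$. It is
characterised by the fact that $K'=(K^\circ-z)^\circ$ has its centroid at the
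origin \cite[Section 10.5]{Sch}. Put $T(x)=x/(1-\ip xz)$. This map is defined on
$K$, its Jacobian is $(1-\ip xz)^{-(n+1)}$, and
\begin{equation}\label{cocycle}
1-\ip{Tx}{y-z}=\frac{1-\ip xy}{1-\ip xz}.
\end{equation}
Hence $T(K)\subset K'$. The same argument for the inverse
$x'\mapsto x'/(1+\ip{x'}z)$ gives $T(K)=K'$.

The Hilbert distance is defined by cross-ratios, so it is preserved. By
\eqref{cocycle}, the map $(x,y)\mapsto(Tx,y-z)$ preserves the measure
$(1-\ip xy)^{-(n+1)}dx\,dy$. By formula \eqref{double} below, $T$ therefore
carries $\mu_K$ to $\mu_{K'}$.
\end{proof}

\subsection{Hilbert balls, one chord at a time}

Let $0\in\inte K$, and write $u(x)=\|x\|_K$ and $v(x)=\|-x\|_K$. The chord
through $0$ and $x\ne0$ has endpoints $-x/v(x)$ and $x/u(x)$. For $x\in\inte K$
this gives
\[
d_K(0,x)=\frac12\ln\frac{1+v(x)}{1-u(x)} .
\]
Solving $d_K(0,x)<R$, we obtain
\begin{equation}\label{hball}
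B_K(0,R)=\{N<r\},\qquad r=\tanh R,\qquad N=\frac{1+r}2\,u+\frac{1-r}2\,v .
\end{equation}
Unless $K$ is symmetric, this set is not a homothetic copy of $K$. The following
lemma shows that the asymmetry can only help.

\begin{lemma}\label{chord}
Let $N$ and $r$ be as in \eqref{hball}, let $0<\sigma<r$, and put
$\alpha=(1-r)/(1-\sigma)$. Then the gauge $Q=u^{1-\alpha/2}v^{\alpha/2}$
satisfies \eqref{hypQ}.
\end{lemma}

\begin{proof}
Fix $x\neq0$ and put $t=v(x)/u(x)$. Since $0<\alpha<1$, we have
$t^\alpha\le1+\alpha(t-1)$. Therefore
\[
\frac{N^2}{u^2}=\Bigl(1+\frac{1-r}2(t-1)\Bigr)^2\ge1+(1-r)(t-1)
\ge\sigma+(1-\sigma)t^\alpha .
\]
As $Q^2=u^2t^\alpha$, this is the first condition. The second follows from
H\"older's inequality on the unit sphere:
\[
|\{Q\le1\}|=\frac1n\int_{S^{n-1}}(u^{-n})^{1-\alpha/2}(v^{-n})^{\alpha/2}
\le|K|^{1-\alpha/2}\,|{-K}|^{\alpha/2}=|K| .\qedhere
\]
\end{proof}

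\begin{proof}[Proof of Theorems \ref{refined} and \ref{hilbert}]
The gauge in \eqref{hball} satisfies $N>ru$ away from $0$. So
Theorem~\ref{refined} follows from Lemma~\ref{chord} and
Proposition~\ref{compare}.

For Theorem~\ref{hilbert}, Lemma~\ref{chart} reduces us to the case where $q=0$
is the centroid of $K$. A projective map between convex bodies takes ellipsoids
to ellipsoids, so this reduction respects the equality case. Now $P(K,0)\le1$,
and the inequality is strict unless $K$ is an ellipsoid.
Theorem~\ref{refined} applies. For an ellipsoid, $(\inte K,d_K,\mu_K)$ is
hyperbolic space, and equality holds for all $q$ and $R$.
\end{proof}

\begin{cor}\label{growth}
For the Holmes--Thompson measure of the Hilbert metric, every ball of radius $R$
has volume at most $2^{-n}\binom{2n}nV_n(R)$. For the Busemann measure, it has
volume at most $C^nV_n(R)$, where $C$ is an absolute constant.
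\end{cor}

\begin{proof}
The dual unit ball of the Hilbert norm at $x$ is $\frac12(L-L)$, where
$L=(K-x)^\circ$. The Rogers--Shephard inequality $|L-L|\le\binom{2n}n|L|$ gives
the first bound. The Bourgain--Milman inequality says that the Busemann density
is at most $C_0^n$ times the Holmes--Thompson density, for an absolute constant
$C_0$. This gives the second bound. Both inequalities can be found in
\cite[Chapter 10]{Sch}.
\end{proof}

In particular we recover Tholozan's bound $n-1$ on the volume entropy.

\subsection{Almost maximal volume and the bottom of the spectrum}

Let $\lambda_1$ denote the bottom of the spectrum of a Hilbert geometry, that is,
the infimum of the Rayleigh quotients of compactly supported Lipschitz functions
\cite{CV}.

\begin{cor}\label{almost}
There are absolute constants $\delta,\lambda>0$, and for each $n$ a number
$\varepsilon_n>0$, with the following property. Suppose that for every
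$q\in\inte K$ there is a radius $R>0$ such that
\[
\mu_K(B_K(q,R))\ge(1-\varepsilon_n)V_n(R).
\]
Then $(\inte K,d_K)$ is $\delta$-hyperbolic, and every plane section $\Sigma$ of
$\inte K$ satisfies $\lambda_1(\Sigma)\ge\lambda$.
\end{cor}

The proof follows the scheme of \cite[Section 1]{CV}. It uses four facts about
properly convex domains of the projective plane, with the Hausdorff topology.
\begin{itemize}
\item[(a)] The group $\mathrm{PGL}_3(\R)$ acts properly on the space of pointed
domains \cite{Bz}.
\item[(b)] A domain that is not strictly convex has a triangle in the closure of
its orbit \cite{Bz}, \cite[Corollaire 2.9]{Ben}.
\item[(c)] The members of a closed invariant family of strictly convex domains
are $\delta$-hyperbolic for a common $\delta$ \cite[Proposition 2.11]{Ben}.
\item[(d)] A $\delta$-hyperbolic domain has $\lambda_1\ge\lambda(\delta)>0$
\cite[Section 2]{CV}.
\end{itemize}

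\begin{proof}
We first choose $\varepsilon_n$ so that every body $K'$ with centroid $0$ and
$P(K',0)\ge(1-\varepsilon_n)^2$ has a linear image lying between $\mathbb B$ and
$\frac32\mathbb B$. If this were impossible, there would be counterexamples
$K_i$ with $P(K_i,0)\to1$. By John's theorem and the inclusion
$-K_i\subset nK_i$, we could assume
$\mathbb B\subset K_i\subset n^{3/2}\mathbb B$. A subsequence would converge to
a body with centroid $0$ and $P=1$. Such a body is a centred ellipsoid, which is
a contradiction.

Let $D$ be the open unit disc. Let $\mathcal F$ be the family of plane domains
$\Sigma$ such that, for each $q\in\Sigma$, some projective map $g$ satisfies
\[
g(q)=0,\qquad D\subset g\Sigma\subset\tfrac32D .
\]
This family is invariant, and it is closed by (a). It contains no triangle,
because the inradius of a triangle is at most half the radius of any disc
containing it. By (b) its members are strictly convex. By (c) and (d) they are
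$\delta$-hyperbolic and satisfy $\lambda_1\ge\lambda$, for absolute constants
$\delta$ and $\lambda$.

Now let $K$ be as in the statement and let $q\in\inte K$. By
Theorem~\ref{refined}, the body $K'$ of Lemma~\ref{chart} satisfies
$P(K',0)^{1/2}\ge1-\varepsilon_n$. By the choice of $\varepsilon_n$, every plane
section of $\inte K$ belongs to $\mathcal F$. In particular $K$ is strictly
convex, so its geodesics are segments. Each geodesic triangle then lies in a
plane section, and the corollary follows.
\end{proof}

\section{An averaging formula for the volume}\label{secformula}

We now prove Proposition~\ref{formula}. For $x\in\inte K$, the projective map
$y\mapsto y/(1-\ip xy)$ sends $K^\circ$ onto $(K-x)^\circ$ and has Jacobian
$(1-\ip xy)^{-(n+1)}$. This gives the expression, used in \cite{Fai},
\begin{equation}\label{double}
\mu_K(A)=\frac1{\omega_n}\int_A\int_{K^\circ}\frac{dy\,dx}{(1-\ip xy)^{n+1}} .
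\end{equation}
In polar coordinates the proposition becomes an identity in one variable. For
$\re w<1$, put
\[
j(w)=\int_0^\infty\!\!\int_0^\infty(ab)^{n-1}e^{-\frac12(a^2+b^2)+wab}\,da\,db .
\]

\begin{lemma}\label{abel}
For $r>0$ and every real $t<1/r$,
\[
\int_0^r\!\!\int_0^1\frac{(ab)^{n-1}}{(1-abt)^{n+1}}\,db\,da
=\frac2{\pi\,n!}\int_0^r\frac{\sigma^n\,j(\sigma t)}{\sqrt{r^2-\sigma^2}}\,d\sigma .
\]
\end{lemma}

\begin{proof}
Both sides are holomorphic in $t$ on the half-plane $\re t<1/r$. It is thus
enough to compare their Taylor coefficients at $0$. Fix $k\ge0$ and put $m=n+k$.
On the left, the coefficient of $t^k$ is
\[
\binom mk\frac{r^m}{m^2}=\frac{\Gamma(m)\,r^m}{n!\,k!\,m}.
\]
On the right we use
\[
\int_0^\infty a^{m-1}e^{-a^2/2}da=2^{\frac m2-1}\Gamma\bigl(\tfrac m2\bigr),
\qquad
\int_0^r\frac{\sigma^m\,d\sigma}{\sqrt{r^2-\sigma^2}}
=\frac{\sqrt\pi\,\Gamma(\frac{m+1}2)}{m\,\Gamma(\frac m2)}\,r^m .
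\]
The coefficient of $t^k$ there is
\[
\frac{2}{\pi\,n!}\cdot\frac{2^{m-2}\sqrt\pi\;
\Gamma(\frac m2)\Gamma(\frac{m+1}2)\,r^m}{k!\,m}.
\]
The two agree by the duplication formula
$\Gamma(\frac m2)\Gamma(\frac{m+1}2)=2^{1-m}\sqrt\pi\,\Gamma(m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{formula}]
Write $x=a\xi$ with $N(\xi)=1$, and $y=b\eta$ with $\|\eta\|_{K^\circ}=1$. There
are finite measures $\nu$ and $\nu'$ on these two level sets such that
\[
dx=a^{n-1}da\,d\nu(\xi),\qquad dy=b^{n-1}db\,d\nu'(\eta).
\]
The hypothesis on $N$ ensures that $\{N<r\}\subset\inte K$, and that
$t=\ip\xi\eta\le\|\xi\|_K<1/r$.

Integrate the identity of Lemma~\ref{abel}, with this $t$, against
$\nu\otimes\nu'$. All integrands are positive, so the order of integration is
immaterial. By \eqref{double}, the left side becomes
$\omega_n\,\mu_K(\{N<r\})$. On the right,
$\iint j(\sigma\ip\xi\eta)\,d\nu\,d\nu'=E_N(\sigma)$.
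\end{proof}

\section{A sharp inequality for Legendre kernels}\label{seckernel}

In this section we prove Theorem~\ref{kernel}. Its constant cannot be improved:
equality holds for
\[
\Delta(x,y)=\tfrac12|x-y|^2,\qquad f(x)=g(x)=e^{-(1-\sigma)|x|^2/2}.
\]
So the theorem says that the Gaussian kernel has the largest
$L^p\to L^{p'}$ norm among all kernels $e^{-\sigma\Delta}$.

The proof is a complex interpolation in the manner of E.~Stein \cite{Ste}.
Because $\Delta\ge0$, the kernel $e^{-w\Delta}$ is bounded for $\re w\ge0$. When
$w$ is imaginary, $\varphi$ and $\psi$ contribute only factors of modulus one,
and what remains is the Fourier transform. We can then use the sharp
Hausdorff--Young inequality of W.~Beckner \cite{Bec}, in the following form. If
$1<s\le2$, $\frac1s+\frac1{s'}=1$ and $\tau\in\R\setminus\{0\}$, then for bounded
complex functions $F,G$ with bounded support
\begin{equation}\label{beckner}
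\Bigl|\iint F(x)G(y)e^{i\tau\ip xy}dx\,dy\Bigr|\le
\Bigl(\frac{2\pi}{|\tau|}\Bigr)^{n/s'}
\Bigl(\frac{s^{1/s}}{(s')^{1/s'}}\Bigr)^{n/2}\|F\|_s\|G\|_s .
\end{equation}
The interpolation domain is chosen so that Gaussians are extremal at every
boundary point.

Fourier analysis was applied to the symmetric Blaschke--Santal\'o inequality by
G.~Bianchi and M.~Kelly \cite{BK}. A relation between that inequality and reverse
hypercontractivity was found by S.~Nakamura and H.~Tsuji \cite{NT}. We do not use
their results.

\begin{proof}[Proof of Theorem \ref{kernel}]
The kernel vanishes where $\varphi$ or $\psi$ is infinite. By monotone
convergence we may therefore assume that $f$ and $g$ are simple functions, that
the sets $X=\{f>0\}$ and $Y=\{g>0\}$ are bounded and of positive measure, and
that $\varphi$ is bounded on $X$ and $\psi$ on $Y$. By homogeneity we may also
assume
\[
\int f^p=\int g^p=\kappa^{n/2}.
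\]
Since $\sigma/p+1/p=1$, we must then bound the integral by
$\kappa^n(1-\sigma^2)^{n/2}$.

\smallskip
\noindent\textbf{First step: an analytic family.}
Let $U=\{z\in\mathbb C:|z|<1,\ \re z>0\}$. For $z\in\overline U\setminus\{1\}$
put
\[
w(z)=\frac{2\pi}{\kappa}\,\frac z{1-z^2},\qquad
I(z)=\int_X\int_Y\bigl(f(x)g(y)\bigr)^{\frac p{1+z}}e^{-w(z)\Delta(x,y)}\,dy\,dx .
\]
As $w(\sigma)=\sigma$, the integral to be estimated is $I(\sigma)$. We have
\[
\re w(z)=\frac{2\pi}\kappa\,\frac{(1-|z|^2)\re z}{|1-z^2|^2}.
\]
So $\re w\ge0$ on $\overline U\setminus\{1\}$, with equality on
$\partial U\setminus\{1\}$. The function $I$ is holomorphic on $U$ and continuous
on $\overline U\setminus\{1\}$. It is bounded, because $\Delta\ge0$ and
$\frac12\le\re\frac1{1+z}\le1$.

\smallskip
\noindent\textbf{Second step: the boundary estimate.}
We claim that
\begin{equation}\label{bdry}
|I(z)|\le\kappa^n|1-z^2|^{n/2}\qquad\text{for }z\in\partial U\setminus\{1\}.
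\end{equation}
By continuity we may suppose $z\ne0$. Write $w(z)=i\tau$, and define
$s\in(1,2]$ by $\frac1s=\re\frac1{1+z}$. Put
\[
F=\mathbf 1_X\,f^{\frac p{1+z}}e^{-i\tau\varphi},\qquad
G=\mathbf 1_Y\,g^{\frac p{1+z}}e^{-i\tau\psi}.
\]
Then $I(z)=\iint F(x)G(y)e^{i\tau\ip xy}dx\,dy$. Also $|F|^s=f^p$ and
$|G|^s=g^p$, so $\|F\|_s\|G\|_s=\kappa^{n/s}$.

If $|z|=1$, then $s=2$ and $2\pi/|\tau|=\kappa|1-z^2|$. In this case
\eqref{beckner} is exactly \eqref{bdry}.

If $z=it$ with $0<|t|\le1$, then
\[
s=1+t^2=|1-z^2|,\qquad s'=\frac s{t^2},\qquad
\frac{2\pi}{|\tau|}=\frac{\kappa s}{|t|}.
\]
In this case \eqref{beckner} gives
\[
|I(z)|^{1/n}\le\Bigl(\frac{\kappa s}{|t|}\Bigr)^{1/s'}
s^{\frac1{2s}-\frac1{2s'}}\,|t|^{1/s'}\,\kappa^{1/s}=\kappa\,s^{1/2}.
\]
This proves \eqref{bdry}.

\smallskip
\noindent\textbf{Third step: the maximum principle.}
On $\overline U\setminus\{1\}$, the numbers $1-z^2$ and $1+w(z)$ are non-zero and
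have non-negative real part. Using principal branches, define for
$\varepsilon>0$
\[
H_\varepsilon(z)=\kappa^{-n}(1-z^2)^{-n/2}\,I(z)\,
\exp\bigl(-\varepsilon\sqrt{1+w(z)}\bigr).
\]
By \eqref{bdry}, $|H_\varepsilon|\le1$ on $\partial U\setminus\{1\}$. As $z\to1$
we have $|w|\to\infty$ and $|1-z^2|^{-1}=O(|w|)$, while
$\re\sqrt{1+w}\ge\sqrt{|w|/2}$. Since $I$ is bounded, $H_\varepsilon(z)\to0$.
The maximum principle gives $|H_\varepsilon(\sigma)|\le1$. Letting
$\varepsilon\to0$, we get $I(\sigma)\le\kappa^n(1-\sigma^2)^{n/2}$.
\end{proof}

We also obtain a functional form of Theorem~\ref{funk}, which extends the
unconditional case treated in \cite{Fai}.

\begin{cor}
Let $0<\sigma<1$. Let $\varphi\colon\R^n\to\R\cup\{+\infty\}$ be a lower
semicontinuous convex function with $0<\int e^{-\varphi}<\infty$, and let
$\varphi^*$ be its Legendre transform. If $e^{-(1-\sigma^2)\varphi}$ has its
barycentre at $0$, for instance if $\varphi$ is even, then
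\[
\iint e^{-\varphi(x)-\varphi^*(y)+\sigma\ip xy}\,dx\,dy
\le\frac{(2\pi)^n}{(1-\sigma^2)^{n/2}} .
\]
\end{cor}

\begin{proof}
Put $c=1-\sigma^2$. The functional Santal\'o inequality \cite{Leh} states that
$\int e^{-\theta}\int e^{-\theta^*}\le(2\pi)^n$ whenever $e^{-\theta}$ has its
barycentre at $0$. For $\theta=c\varphi$ it reads
$\int e^{-c\varphi}\int e^{-c\varphi^*}\le\kappa^n$. Now apply
Theorem~\ref{kernel} with $\psi=\varphi^*$, $f=e^{-(1-\sigma)\varphi}$ and
$g=e^{-(1-\sigma)\varphi^*}$.
\end{proof}

\section{Moments of symmetric bodies}\label{secmom}

We finish with Theorem~\ref{moments}. Here the cosine transform takes the place
of the Fourier transform, and the complex parameter is the order of the moment.

Give $S^{n-1}$ its uniform probability measure, and let $\pi_k$ be the orthogonal
projection onto spherical harmonics of degree $2k$. For real $s>-1$, consider the
operator with kernel $|\ip\theta{\theta'}|^s$, normalised so that it fixes the
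constants. By the Funk--Hecke formula (see for instance \cite{Rub}), it acts on
harmonics of degree $2k$ as multiplication by
\[
m_k(s)=\prod_{l=0}^{k-1}\frac{s-2l}{s+n+2l}.
\]
These rational functions satisfy $|m_k(s)|\le1$ on the half-plane
$\Pi=\{\re s\ge-n/2\}$, because
\[
|s+n+2l|^2-|s-2l|^2=(n+4l)(2\re s+n).
\]

\begin{proof}[Proof of Theorem \ref{moments}]
Let $M_s(K)$ denote the left side of the inequality, and put $P=P(K,0)$. The
radial functions $\rho=1/\|\cdot\|_K$ and $\rho_\circ=1/\|\cdot\|_{K^\circ}$ are
even, continuous and positive on $S^{n-1}$. For $s\in\Pi$ define
\[
\Phi(s)=\sum_{k\ge0}m_k(s)\int_{S^{n-1}}
\pi_k(\rho^{n+s})\;\pi_k(\rho_\circ^{n+s}).
\]
The maps $s\mapsto\rho^{n+s}$ and $s\mapsto\rho_\circ^{n+s}$ are entire with
values in $L^2(S^{n-1})$. So the series converges uniformly on compact subsets of
$\Pi$, and $\Phi$ is continuous on $\Pi$ and holomorphic in its interior. By the
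Cauchy--Schwarz inequality,
\[
|\Phi(s)|\le\|\rho^{n+s}\|_2\,\|\rho_\circ^{n+s}\|_2 .
\]
Hence $\Phi$ is of exponential type. Moreover $|\Phi|\le P^{1/2}$ on the line
$\re s=-n/2$, since $\int\rho^n=|K|/\omega_n$ and
$\int\rho_\circ^n=|K^\circ|/\omega_n$.

For real $s>-1$, polar coordinates and the Funk--Hecke formula give
\[
\Phi(s)=M_s(K)/M_s(\mathbb B).
\]
As $K$ is symmetric, $|\ip xy|\le1$ on $K\times K^\circ$. So
$M_s(K)\le|K||K^\circ|$ for $s\ge0$. On the other hand, for each
$\varepsilon>0$ the set $\{\ip xy\ge e^{-\varepsilon}\}$ has positive measure in
$\mathbb B\times\mathbb B$. So
$M_s(\mathbb B)\ge c_\varepsilon e^{-\varepsilon s}$ for $s\ge0$, with
$c_\varepsilon>0$.

It follows that $\Phi_\varepsilon(s)=e^{-\varepsilon(s+n/2)}\Phi(s)$ is bounded
on the real half-line $[-n/2,\infty)$ as well as on $\partial\Pi$. The
Phragm\'en--Lindel\"of theorem, applied in each of the two quadrants into which
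this half-line divides $\Pi$, shows that $\Phi_\varepsilon$ is bounded on $\Pi$.
A bounded holomorphic function on a half-plane is bounded by the supremum of its
boundary values, so $|\Phi_\varepsilon|\le P^{1/2}$. Letting $\varepsilon\to0$
proves the inequality.

Finally, $P\le1$ with equality only for ellipsoids. Since $M_s$ is invariant
under $\mathrm{GL}_n(\R)$, every centred ellipsoid attains the value
$M_s(\mathbb B)$.
\end{proof}

\end{document}
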